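\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\bfm}{\boldsymbol{m}}
\newcommand{\bfw}{\boldsymbol{w}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ess}{\mu^{\mathrm{ess}}}
\newcommand{\prep}{\mathrm{prep}}
\DeclareMathOperator{\card}{card}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Preperiodic points in subvarieties of $(\PP)^n$]{The number of preperiodic points in subvarieties of products of projective lines}
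\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the dynamical Manin--Mumford and Bogomolov theorems depend on the degree of the subvariety, for a fixed split endomorphism of $(\PP)^n$ over $\Qb$ with at most one exceptional coordinate.
A variety defined in multidegree $(m_1,\ldots,m_n)$ has $O(m_1\cdots m_n)$ maximal preperiodic subvarieties, up to a power of $\log(m_1\cdots m_n)$.
An irreducible variety $X$ which is not weakly special has essential minimum at least $c/\deg(X)$.

These are dynamical counterparts of conjectures of Ruppert and of Amoroso and David on algebraic tori. The first bound is optimal apart from the logarithm, and the second is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, let $f_1,\ldots,f_n\in\Qb(z)$ be rational maps of the same degree $d\geq 2$, and let $\Phi=(f_1,\ldots,f_n)$ act on $(\PP)^n$.
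An irreducible subvariety is \emph{preperiodic} if its orbit under $\Phi$ is finite.
A rational map is \emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`es map.
Throughout this article, \emph{at most one of the $f_l$ is exceptional}.

The dynamical Manin--Mumford conjecture predicts that the preperiodic points of a variety $V\subset(\PP)^n$ lie in finitely many preperiodic subvarieties of $V$.
Ghioca, Nguyen and Ye \cite{GNY19,GNY18} proved it, together with its Bogomolov analogue for points of small canonical height. One step of the proof was completed by Mavraki, Schmidt and Wilms \cite{MSW23}.

Uniform versions were then obtained for particular families by DeMarco, Krieger and Ye \cite{DKY22}, and for one-parameter families by Mavraki and Schmidt \cite{MS25}.
Recently, Ji and Yap \cite{JY26} bounded the number of maximal preperiodic subvarieties of $V$ by a constant $N(n,d,\deg V)$. They also obtained a lower bound for the canonical height of a hypersurface, with a constant $c(n,d,\deg V)$. See also DeMarco and Mavraki \cite{DM26}.
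These theorems concern families of varieties of bounded degree, and they do not say how $N$ and $c$ vary with the degree, even when $\Phi$ is fixed.

For power maps, whose preperiodic points in $\mathbb{G}_{\mathrm m}^n$ are the torsion points, much more is known.
Ruppert \cite{Rup93} conjectured that a hypersurface of multidegree $(m_1,\ldots,m_n)$ has $O(m_1\cdots m_n)$ isolated torsion points.
After the work of Beukers and Smyth \cite{BS02} on curves, and bounds of Amoroso and Viada \cite{AV09} with a logarithmic loss, the conjecture was proved by Mart\'inez \cite{Mar19}.
For heights, Amoroso and David \cite{AD03} showed that a hypersurface $X$ which is not a translate of a subtorus has essential minimum at least $c/\deg(X)$, up to a power of $\log\deg(X)$. They conjectured that the logarithm is superfluous.
All these proofs use the Galois action on roots of unity or congruences between them, and neither is available for a general rational map.

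Let us transpose the two conjectures to $\Phi$.
Let $L_l$ be the pullback of $\mathcal O(1)$ from the $l$-th factor, and let $\hh_l$ be the canonical height of $f_l$. For $\bfm\in\mathbb{N}_{>0}^n$ we put
\[
L_{\bfm}=\sum_l m_lL_l,\qquad \hh_{\bfm}(z)=\sum_l m_l\hh_l(z_l),\qquad |\bfm|=m_1\cdots m_n,\qquad \ell(\bfm)=1+\log|\bfm|,
\]
and $\deg_{\bfm}(X)=L_{\bfm}^{\dim X}\cdot X$. We omit the subscript when $\bfm=(1,\ldots,1)$.
A variety is \emph{defined in multidegree $\bfm$} if it is the common zero set of multihomogeneous forms of multidegree $\bfm$.
The \emph{essential minimum} $\ess(X)$ of an irreducible variety $X$ over $\Qb$ is the infimum of the $\theta$ such that $\{z\in X(\Qb)\mid \hh(z)\leq\theta\}$ is Zariski dense in $X$.
We call $X$ \emph{weakly special} if, up to the order of the factors, it is the product of an arbitrary point and a preperiodic variety. Either factor may be absent.

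\begin{problem}\label{P1}
Does a variety defined in multidegree $\bfm$ have at most $c(\Phi)|\bfm|$ maximal preperiodic subvarieties?
\end{problem}

\begin{problem}\label{P2}
Is $\ess(X)\geq c(\Phi)/\deg(X)$ for every $X$ which is not weakly special?
\end{problem}

We know of no earlier bound for these problems with a specified dependence on the degree.
Our first main result answers Problem \ref{P1} up to a logarithmic factor. We write $V_\prep^r$ for the union of the $r$-dimensional maximal preperiodic subvarieties of $V$.

\begin{theorem}\label{count}
There is a constant $c=c(\Phi)$ such that, for every complex variety $V\subset(\PP)^n$ defined in multidegree $\bfm$ and every $r$,
\[
\deg_{\bfm}(V_\prep^r)\leq c\,|\bfm|\,\ell(\bfm)^{(n-r)(n-r-1)/2}.
\]
\end{theorem}

In particular, an irreducible curve of bidegree $(m_1,m_2)$, with $m_1,m_2\geq1$, which is not preperiodic has $O(m_1m_2\log(2m_1m_2))$ preperiodic points.
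Our second main result answers Problem \ref{P2} with no loss.

\begin{theorem}\label{height}
There is a constant $c=c(\Phi)>0$ with the following properties.
\begin{itemize}
\item[(a)] Let $X$ be an irreducible hypersurface over $\Qb$ of multidegree $\bfm\in\mathbb{N}_{>0}^n$ which is not preperiodic. The points $z\in X(\Qb)$ with $\hh_{\bfm}(z)\leq c$ lie in a divisor $E\subset X$ with $\deg_{\bfm}(E)\leq c^{-1}|\bfm|\ell(\bfm)$.
\item[(b)] Every irreducible variety $X$ over $\Qb$ which is not weakly special satisfies $\ess(X)\geq c/\deg(X)$.
\end{itemize}
\end{theorem}

Both theorems come from a lower bound on curves which takes the genus into account.

\begin{theorem}\label{genus}
There is a constant $c=c(f_1,f_2)>0$ with the following property. Let $C$ be a smooth connected projective curve of genus $\gamma$ over $\Qb$, and let $x,y:C\to\PP$ have degrees $a,b\geq1$. If the image of $(x,y)$ is not preperiodic under $(f_1,f_2)$, then
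\[
\frac{\hh_1(x(P))}{a}+\frac{\hh_2(y(P))}{b}\geq\frac{c}{a+b+\gamma}
\]
for all but finitely many $P\in C(\Qb)$.
\end{theorem}

For instance, if two rational functions $x,y$ of equal degree do not parametrize a preperiodic curve, then $\hh_1(x(t))+\hh_2(y(t))\geq c/2$ for all but finitely many $t$, however large that degree is.

Unlike those of \cite{JY26}, our constants depend on $\Phi$. They are not effective. We do not know whether the logarithm in Theorem \ref{count} can be removed.

\medskip

To prove Theorem \ref{genus}, we compose $x$ and $y$ with iterates until both degrees are comparable to $a+b+\gamma$.
Over a suitable disc, a positive proportion of the curve then consists of graphs in a normal family.
This way of counting graphs comes from the theory of laminar currents \cite{Duj03,dT04}, and Ji and Xie \cite{JX26} used it to study the genus of small curves in families of rational maps.
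If the height is too small, the arithmetic Hodge index theorem forces the limit graphs to match the two equilibrium measures.
A rigidity theorem of Ji and Xie \cite{JX23} places these graphs on preperiodic curves, and the product formula forbids concentration near such a curve.

Next, in Proposition \ref{det}, we find a form of controlled multidegree through the small points of a variety of any dimension.
This is a quantitative version of Zhang's inequality. Other versions are due to David and Philippon \cite{DP99} and to Mavraki and Yap \cite{MY25}. Here we need a nearly optimal degree, and we obtain it from a determinant in one variable.

Finally, we adjust the multidegree by comparing Hilbert functions and conclude by a double induction. Both techniques were used for tori by Amoroso and Viada \cite{AV09} and Mart\'inez \cite{Mar19}.

\section{Preliminaries}

Varieties are reduced and defined over $\Qb\subset\CC$, unless we say otherwise. The constants implied by $O$ and $\ll$ depend only on $\Phi$.
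We denote by $x_1,\ldots,x_n$ the coordinates and by $R_{\bfm}$ the space of forms of multidegree $\bfm$. Multidegrees are compared componentwise.

\subsection{Preperiodic subvarieties}
Preperiodic points are algebraic, and they are Zariski dense in every preperiodic subvariety by \cite[Theorem 5.1]{Fak03}. Hence the complex preperiodic subvarieties are defined over $\Qb$, and there are countably many of them.
A map $\Psi=(f_1^{s_1},\ldots,f_n^{s_n})$ with $s_l\geq0$ is finite and commutes with $\Phi$. So an irreducible variety $X$ is preperiodic if and only if $\Psi(X)$ is.
Note also that a weakly special variety containing a preperiodic point is preperiodic.

Let $X$ be irreducible of dimension $r$. For $J\subset\{1,\ldots,n\}$ with $r$ elements, put $m_J=\prod_{l\in J}m_l$ and $e_J=(\prod_{l\in J}L_l)\cdot X$. Thus $e_J$ is the degree of $X\to(\PP)^J$ if this map is dominant, and $e_J=0$ otherwise. Since $L_l^2=0$,
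\begin{equation}\label{degree}
\deg_{\bfm}(X)=r!\sum_J m_Je_J.
\end{equation}
Given $I$ with $e_I>0$, we say that $j\notin I$ is \emph{free} if $x_j$ is not constant on $X$ and there is no $i\in I$ for which $(x_i,x_j)(X)$ is a preperiodic curve of $(f_i,f_j)$.

\begin{lemma}\label{free}
If $X$ is not weakly special and $e_I>0$, then some $j\notin I$ is free.
\end{lemma}

\begin{proof}
Suppose that no index is free. After discarding the constant coordinates, we have to show that $X$ is preperiodic.
For each $j\notin I$ there is $i(j)\in I$ such that $Z_j=(x_{i(j)},x_j)(X)$ is a preperiodic curve, and $Z_j$ dominates both factors.
Then $\Phi^k(X)$ lies in the set defined by
\[
(x_{i(j)},x_j)\in(f_{i(j)},f_j)^k(Z_j)\qquad\text{for all } j\notin I.
\]
This set is finite over $(\PP)^I$, so $\Phi^k(X)$ is one of its components. Only finitely many such sets occur as $k$ varies.
\end{proof}

\subsection{Canonical heights}
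Fix a totally imaginary number field $K\subset\CC$ over which $\Phi$ is defined, and let $v_0$ be the place given by the inclusion.
For a place $v$ of a finite extension $K'$, the absolute value $|\cdot|_v$ extends a standard one of $\mathbb{Q}$ and has weight $n_v=[K'_v:\mathbb{Q}_v]/[K':\mathbb{Q}]$. We denote the Weil height by $h$.

Choose a homogeneous lift $F_l$ of $f_l$ over $K$. Let $F^{(s)}_{l,0},F^{(s)}_{l,1}$ be the components of its $s$-th iterate, so that $f_l^s=F^{(s)}_{l,0}/F^{(s)}_{l,1}$.
The Green functions $\mathcal G_{l,v}=\lim d^{-s}\log\|F_l^s\|_v$ satisfy $\mathcal G_{l,v}\circ F_l=d\,\mathcal G_{l,v}$ and $|\mathcal G_{l,v}-\log\|\cdot\|_v|\leq\theta_v$. Here $\theta_v$ depends only on the place of $K$ below $v$, and it vanishes for almost all $v$. Therefore
\begin{equation}\label{green}
\log|F^{(s)}_{l,\epsilon}|_v\leq d^s\,\mathcal G_{l,v}+\theta_v\qquad(s\geq0,\ \epsilon=0,1).
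\end{equation}
We have $\hh_l=\sum_v n_v\mathcal G_{l,v}=h+O(1)$, and $\hh_l\geq0$ vanishes exactly at the preperiodic points.

The following spanning sets are those of Baker \cite{Bak06} and Looper \cite{Loo24}, up to small changes.

\begin{lemma}\label{span}
Let $\bfw\in\mathbb{N}_{>0}^n$. The forms of any given multidegree $\leq\bfw$ are spanned by products of $O(\ell(\bfw))$ of the forms $F^{(s)}_{l,\epsilon}$.
\end{lemma}

\begin{proof}
It suffices to treat binary forms of degree $k\geq1$. Take $s\geq0$ maximal with $2d^s-1\leq k$.
The forms $F^{(s)}_{l,0}$ and $F^{(s)}_{l,1}$ are coprime of degree $d^s$, so their ideal contains all forms of degree $k$.
The cofactors have degree $k-d^s\leq(1-\frac1{2d})k$. Repeating this, we reach degree $0$ in at most $1+2d\log k$ steps.
\end{proof}

For $f=f_l$, the Green functions define a semipositive adelic metric on $\mathcal O(1)$, see \cite{Zha95}. The resulting adelic line bundle $\Lb_f$ has height function $\hh_f=\hh_l$ and satisfies $f^*\Lb_f\simeq d\Lb_f$ and $\Lb_f^2=0$.
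Its curvature at $v_0$ is the equilibrium measure $\mu_f$. This probability measure has continuous local potentials and no atoms, and its support is the Julia set of $f$.

We use three facts about integrable adelic line bundles on a smooth projective curve. Intersection numbers are normalized so as not to depend on the number field.
\begin{itemize}
\item[(H1)] If $\deg N=0$, then $\overline N^2\leq0$. This is the Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ17}.
\item[(H2)] If $\overline M$ and $\overline N$ are semipositive and $P$ is a nonzero section of $M$, then \cite{CLT09}
\[
\overline M\cdot\overline N=h_{\overline N}(\operatorname{div}P)-\sum_v n_v\int\log\|P\|_v\,c_1(\overline N)_v,
\]
where $c_1(\overline N)_v$ is a positive measure of mass $\deg N$.
\item[(H3)] If $\overline M$ is semipositive, $\deg M>0$ and $\theta<\overline M^2/(2\deg M)$, then only finitely many points have $h_{\overline M}\leq\theta$ \cite[Theorem 1.10]{Zha95}.
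\end{itemize}

\subsection{Hilbert function}
We write $H(X;\bfm)$ for the dimension of the quotient of $R_{\bfm}$ by the forms vanishing on $X$. Chardin's bound \cite{Cha89}, applied in the projective embedding given by $L_{\bfm}$, reads as follows.

\begin{theorem}\label{chardin}
If $X$ is equidimensional of dimension $r$, then $H(X;k\bfm)\leq\binom{k+r}{r}\deg_{\bfm}(X)$ for every $k\geq1$.
\end{theorem}

Lower bounds go back to Chardin and Philippon \cite{CP99}. We need a multihomogeneous version with an extra property, which we prove with the classical Bezoutian.

\begin{lemma}\label{bezoutian}
Let $G_1,\ldots,G_n$ be forms of multidegree $\leq\bfm$, and let $Y$ be a finite set of isolated points of their common zero set. For each $y\in Y$ there is $P_y\in R_{(n+1)\bfm}$ such that
\begin{itemize}
\item[(i)] $P_y(y)\neq0$, and $P_y$ vanishes at the other points of $Y$;
\item[(ii)] $P_y\in(G_1,\ldots,G_n,u)$ for every form $u$ of multidegree $\leq\bfm$ with $u(y)\neq0$.
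\end{itemize}
\end{lemma}

\begin{proof}
Choose coordinates on the factors so that $Y\subset\mathbb{A}^n$, and dehomogenize. With new variables $w_1,\ldots,w_n$, write
\[
G_i(x)-G_i(w)=\sum_l M_{il}(x,w)(x_l-w_l),
\]
where $M_{il}$ has multidegree $\leq\bfm$ in $x$. Let $\Delta=\det(M_{il})$, and let $(M^*_{li})$ be the adjugate matrix.

Let $\mathcal A$ be the local ring of $\Qb[w]/(G_1(w),\ldots,G_n(w))$ at $y$. It has finite dimension.
Since $G_i(w)=\sum_lM_{il}(y,w)(w_l-y_l)$, the determinant $\Delta(y,w)$ generates the socle of $\mathcal A$ \cite[Corollary 2.3.10]{BH98}. In particular it is not zero.
Choose a linear form $\tau$ on $\mathcal A$ with $\tau(\Delta(y,w))\neq0$, and put $P_y(x)=\tau(\Delta(x,w))$.

In $\mathcal A[x]$ we have
\begin{equation}\label{cramer}
(x_l-w_l)\Delta(x,w)=\sum_iM^*_{li}(x,w)G_i(x).
\end{equation}
If $y'\in Y\setminus\{y\}$, some $y'_l-w_l$ is a unit of $\mathcal A$. Hence $\Delta(y',w)=0$ in $\mathcal A$, which gives (i).

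For (ii), write $u(x)-u(w)=\sum_lu_l(x,w)(x_l-w_l)$ in the same way. By \eqref{cramer},
\[
u(w)\Delta=u(x)\Delta-\sum_{i,l}u_lM^*_{li}G_i(x).
\]
We divide by the unit $u(w)$ and apply $\tau$. This expresses $P_y$ in terms of $u,G_1,\ldots,G_n$, with coefficients of multidegree $\leq n\bfm$. It remains to homogenize in multidegree $(n+1)\bfm$.
\end{proof}

We say that an irreducible variety $X$ of dimension $r$ is \emph{incompletely defined in multidegree $\bfm$} if it is a component of a variety defined in multidegree $\bfm$.
Taking general linear combinations of the equations, we see that $X$ is then a component of the zero set of $n-r$ forms in $R_{\bfm}$. B\'ezout's theorem gives $\deg_{\bfm}(X)\leq n!\,|\bfm|$.

\begin{corollary}\label{lower}
Let $X$ be irreducible of dimension $r$ and incompletely defined in multidegree $\bfm$.
\begin{itemize}
\item[(a)] $H(X;(n+1)k\bfm)\geq k^r\deg_{\bfm}(X)$ for every $k\geq1$.
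\item[(b)] If $r=1$, the geometric genus of $X$ is at most $n\deg_{\bfm}(X)+1$.
\end{itemize}
\end{corollary}

\begin{proof}
By Bertini's theorem, $r$ general forms in $R_{k\bfm}$ cut $X$ in a set $Y$ of $k^r\deg_{\bfm}(X)$ smooth points. These points are isolated common zeros of the $r$ forms and of $n-r$ equations of $X$ as above. Lemma \ref{bezoutian}(i) now gives (a).

For (b), take $k=1$ and put $e=\deg_{\bfm}(X)$. For $\nu\geq n+1$, the forms in $R_{\nu\bfm}$ take arbitrary values on $Y$.
On the normalization of $X$, of genus $\gamma$, we thus have $h^0(\nu L_{\bfm})=h^0((\nu-1)L_{\bfm})+e$. Hence $h^0(\nu L_{\bfm})\geq(\nu-n)e$.
For large $\nu$ the left side equals $\nu e+1-\gamma$, so $\gamma\leq ne+1$.
\end{proof}

\section{Curves of small height}

In this section $f$ and $g$ are two of the coordinates of $\Phi$, with distinct indices. So at least one of them is not exceptional.
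Preperiodic curves are those of $(f,g)$.

By a \emph{triple} $(C,x,y)$ we mean a smooth connected projective curve over $\Qb$ with two nonconstant maps to $\PP$. Its \emph{image} is $(x,y)(C)$.
We write $a=\deg x$, $b=\deg y$ and $\gamma$ for the genus of $C$, and we put
\[
\langle x,y\rangle=x^*\Lb_f\cdot y^*\Lb_g.
\]
Note that $(x^*\Lb_f)^2=(y^*\Lb_g)^2=0$ and $\langle f^s\circ x,g^t\circ y\rangle=d^{s+t}\langle x,y\rangle$.

The dynamical input is the following special case of \cite[Theorem 1.7]{JX23}.

\begin{theorem}[Ji--Xie]\label{rigidity}
Let $U$ be a round disc meeting the Julia set of $f$, and let $\varphi:U\to\PP(\CC)$ be holomorphic and injective. Assume that $\mu_f=\lambda\varphi^*\mu_g$ on $U$ for some $\lambda>0$. Then the graph of $\varphi$ lies in an irreducible algebraic curve which is preperiodic under $(f^s,g^t)$ for some $s,t\geq1$.
\end{theorem}

Here necessarily $s=t$, so the curve is preperiodic under $(f,g)$. Indeed, some image of it dominates both factors and is invariant under $(f^{sk},g^{tk})$ for some $k\geq1$. The induced self-map of this image has degree $d^{sk}$ and also degree $d^{tk}$.

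\begin{proposition}\label{balanced}
There are $c>0$ and a finite set $\mathcal Z$ of preperiodic curves with the following property. If a triple satisfies $\gamma\leq a$ and $d^{-1}\leq a/b\leq d$, and its image is not in $\mathcal Z$, then $\langle x,y\rangle\geq ca$.
\end{proposition}

\begin{proof}
Assume the contrary. The preperiodic curves are countable, so there is a sequence of triples $(C_k,x_k,y_k)$ satisfying the two conditions on $a,b,\gamma$, such that
\begin{equation}\label{small}
\langle x_k,y_k\rangle\leq a_k/k,
\end{equation}
and such that each preperiodic curve is the image of only finitely many of them.
We may assume that $\lambda_k=a_k/b_k$ tends to some $\lambda\in[d^{-1},d]$.

Let the $k$-th triple be defined over a finite extension $K_k$ of $K$. The places of $K_k$ above $v_0$ correspond to the $K$-embeddings $\sigma:K_k\to\CC$. Each has weight $\kappa/[K_k:K]$, where $\kappa=2/[K:\mathbb{Q}]$. We drop the index $k$ from $C,x,y,a,b,\gamma$.

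\medskip
\emph{Step 1: a normal family of graphs.}
Fix $T=2(8+3d)$ disjoint round discs meeting the Julia set of $f$.
A \emph{sheet} over one of these discs $\Omega$ is a connected component of $x^{-1}(\Omega)\subset C^\sigma(\CC)$ on which $x$ has degree one and $y$ omits $0,1,\infty$.

By the Riemann--Hurwitz formula, a component on which $x$ has degree $e\geq2$ carries ramification at least $e-1\geq e/2$. The total ramification of $x$ is $2\gamma-2+2a\leq4a$. Moreover, $y^{-1}(\{0,1,\infty\})$ has at most $3b\leq3da$ points.
Hence each $C^\sigma$ has at least $(T-8-3d)a=Ta/2$ sheets over the $T$ discs together.
After passing to a subsequence, there is a single disc $\Omega$ over which the number of sheets, averaged over $\sigma$, is at least $a/2$. From now on we only consider sheets over $\Omega$.

A sheet $S$ defines a holomorphic map $\varphi_S=y\circ(x|_S)^{-1}$ on $\Omega$.
Let $\mathcal F$ be the closure, for locally uniform convergence in $\PP(\CC)$, of the set of holomorphic maps on $\Omega$ omitting $0,1,\infty$. By Montel's theorem, $\mathcal F$ is a compact metrizable space.
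The measures
\[
\nu_k=\frac1{a[K_k:K]}\sum_\sigma\ \sum_{S\subset C^\sigma}\delta_{\varphi_S}
\]
on $\mathcal F$ have mass between $1/2$ and $1$. We may assume that they converge weakly to a measure $\nu\neq0$.

\medskip
\emph{Step 2: the limit graphs match the equilibrium measures.}
Let $\chi\neq0$ be a smooth real function with compact support in $\Omega$, and let $\mathcal E=-\int\chi\,dd^c\chi>0$. Put
\[
\Lambda(\varphi,\lambda')=\int\chi\,d\mu_f-\lambda'\int\chi\,\varphi^*\mu_g .
\]
Write $\mu_g=\omega+dd^cu$, with $\omega$ smooth and $u$ continuous. The last integral equals $\int\chi\,\varphi^*\omega+\int(u\circ\varphi)\,dd^c\chi$, so $\Lambda$ is continuous on $\mathcal F\times[d^{-1},d]$.

The adelic $\mathbb{Q}$-line bundle $\overline N=x^*\Lb_f-\lambda_ky^*\Lb_g$ has degree zero, and $\overline N^2=-2\lambda_k\langle x,y\rangle$.
Put $\Lambda_S=\Lambda(\varphi_S,\lambda_k)$. Let $\psi$ be the smooth function on the surfaces $C^\sigma(\CC)$ which equals $(\Lambda_S/\mathcal E)\,\chi\circ x$ on each sheet $S$ and vanishes elsewhere.
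Multiply the metric of $\overline N$ by $e^{-\psi}$ at the places above $v_0$. Applying (H1) to the new metric gives
\begin{align*}
0&\geq\overline N^2+\frac{\kappa}{[K_k:K]}\sum_\sigma\Big(2\int_{C^\sigma}\psi\,c_1(\overline N)+\int_{C^\sigma}\psi\,dd^c\psi\Big)\\
&=-2\lambda_k\langle x,y\rangle+\frac{\kappa}{[K_k:K]}\sum_{\sigma,S}\frac{\Lambda_S^2}{\mathcal E}.
\end{align*}
By \eqref{small}, it follows that
\[
\int\Lambda(\varphi,\lambda_k)^2\,d\nu_k(\varphi)\leq\frac{2d\,\mathcal E}{\kappa k}.
\]
In the limit, $\Lambda(\cdot,\lambda)$ vanishes on the support of $\nu$. As $\chi$ is arbitrary, every $\varphi$ in this support satisfies $\mu_f=\lambda\varphi^*\mu_g$ on $\Omega$.

\medskip
\emph{Step 3: the limit measure has an atom.}
Such a $\varphi$ is not constant, since $\mu_f(\Omega)>0$. The Julia set has no isolated points, so $\varphi$ is injective on a small round disc meeting it.
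By Theorem \ref{rigidity} and analytic continuation, the graph of $\varphi$ over $\Omega$ lies in a preperiodic curve.
There are countably many such curves, and each contains finitely many graphs over $\Omega$. So the support of $\nu$ is countable.
Hence $\nu(\{\varphi_0\})>0$ for some $\varphi_0$, whose graph lies in a preperiodic curve $Z$.

\medskip
\emph{Step 4: the product formula excludes atoms.}
Let $P$ be a form over $K$, of bidegree $(p,q)$, defining the union of the $K$-conjugates of $Z$. These conjugates are preperiodic, so $P$ does not vanish on the image of $C_k$ for large $k$.

Measure $P$ with the canonical metrics. For each place $v$ of $K$ choose $\rho_v\geq0$ with $\log\|P\|_v\leq\rho_v$ everywhere and $\rho_v=0$ for almost all $v$. Put $\rho=\sum_vn_v\rho_v$.
We apply (H2) to $p\,x^*\Lb_f+q\,y^*\Lb_g$ and $x^*\Lb_f$. Since $\hh_f\geq0$, we get
\[
\sum_vn_v\int\big(\rho_v-\log\|P\|_v\big)\,c_1(x^*\Lb_f)_v\leq q\langle x,y\rangle+a\rho,
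\]
where $v$ now runs over the places of $K_k$. All the integrands are nonnegative. Keeping only the sheets, and using \eqref{small}, we find $\kappa\int\Gamma\,d\nu_k\leq q+\rho$, where
\[
\Gamma(\varphi)=\int_\Omega\big(\rho_{v_0}-\log\|P(z,\varphi(z))\|_{v_0}\big)\,d\mu_f(z)\in[0,+\infty].
\]
By Fatou's lemma, $\Gamma$ is lower semicontinuous on $\mathcal F$. Therefore $\int\Gamma\,d\nu\leq\liminf\int\Gamma\,d\nu_k<+\infty$.
But $\Gamma(\varphi_0)=+\infty$ and $\nu(\{\varphi_0\})>0$, a contradiction.
\end{proof}

The next statement contains Theorem \ref{genus}. The finiteness of the excluded set will allow us to apply it to general fibres of a variety.

\begin{theorem}\label{curves}
There are $c>0$ and, for each $Q\geq1$, a finite set $\mathcal Z_Q$ of preperiodic curves with the following property. If a triple satisfies $a+b+\gamma\leq Q$ and its image is not in $\mathcal Z_Q$, then
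\[
\frac{\hh_f(x(P))}{a}+\frac{\hh_g(y(P))}{b}\geq\frac{c}{a+b+\gamma}
\]
for all but finitely many $P\in C(\Qb)$.
\end{theorem}

\begin{proof}
Let $c_0$ and $\mathcal Z$ be given by Proposition \ref{balanced}. Let $\mathcal Z_Q$ be the set of components of the curves $(f^s,g^t)^{-1}(Z)$, with $Z\in\mathcal Z$ and $d^s,d^t\leq dQ$.

Put $q=a+b+\gamma$, and choose $s,t\geq0$ such that $d^sa$ and $d^tb$ lie in $[q,dq)$. Proposition \ref{balanced} applies to $(C,f^s\circ x,g^t\circ y)$, so
\[
\langle x,y\rangle\geq d^{-s-t}c_0\,d^sa\geq\frac{c_0\,ab}{dq}.
\]
The bundle $\overline M=b\,x^*\Lb_f+a\,y^*\Lb_g$ has degree $2ab$, and $\overline M^2=2ab\langle x,y\rangle$.
By (H3), all but finitely many points satisfy $b\,\hh_f(x(P))+a\,\hh_g(y(P))\geq\langle x,y\rangle/4$. The result follows with $c=c_0/(4d)$.
\end{proof}

\section{Interpolation of small points}\label{interpolation}

We now pass from curves to varieties of any dimension. Until the end of Proposition \ref{det} we fix the following data:
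\begin{itemize}
\item an irreducible variety $X$ of dimension $r\geq1$, incompletely defined in multidegree $\bfm$, with $D=\deg_{\bfm}(X)$;
\item a set $I$ for which $m_Ie_I$ is maximal;
\item a free index $j\notin I$.
\end{itemize}
Choose $i\in I$ so that, for $I'=I\setminus\{i\}$, the number $m_{I'}e_{I'\cup\{j\}}$ is as large as possible. Put
\[
A=e_I,\qquad B=e_{I'\cup\{j\}}.
\]
The function $x_j$ is not constant, so it can be exchanged with an element of the transcendence basis $(x_l)_{l\in I}$. Hence $B>0$.
By \eqref{degree} and the maximality of $I$,
\begin{equation}\label{maximal}
r!\,m_IA\geq2^{-n}D\qquad\text{and}\qquad m_l\,e_{I'\cup\{l\}}\leq m_iA\quad(l\notin I').
\end{equation}

The coordinate $x_j$ may have a much smaller degree than $x_i$, and we give it more weight to compensate. Let $\bfm'$ be obtained from $\bfm$ by replacing $m_j$ with
\[
m'_j=\lceil m_iA/B\rceil .
\]
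By \eqref{maximal}, we have $m_j\leq m'_j\leq2m_iA/B$. The first lemma shows that this change costs little.

\begin{lemma}\label{weights}
We have $\deg_{\bfm'}(X)\ll D$ and $\ell(\bfm')\ll\ell(\bfm)$.
\end{lemma}

\begin{proof}
The second bound follows from $m'_j\leq2D\leq2\,n!\,|\bfm|$.

For the first, let $M=\sum_{l\in I}m_lL_l$. Then $M^r\cdot X\geq2^{-n}D$ by \eqref{maximal}, and $M^{r-1}L_{\bfm}\cdot X\leq D$.
Siu's criterion \cite[Theorem 2.2.15]{Laz04} says that a difference $M_1-M_2$ of nef classes on $X$ is big as soon as $M_1^r>rM_1^{r-1}M_2$. So $\kappa M-L_{\bfm}$ is big on $X$ for $\kappa=r2^n+1$.
Its intersection with $r-1$ nef classes is therefore nonnegative. Replacing $L_{\bfm}$ by $\kappa M$ one factor at a time, and using the choice of $i$, we obtain
\[
L_jL_{\bfm}^{r-1}\cdot X\leq\kappa^{r-1}L_jM^{r-1}\cdot X\ll m_{I'}B .
\]
As $L_j^2=0$, it follows that
\[
\deg_{\bfm'}(X)=D+r(m'_j-m_j)\,L_jL_{\bfm}^{r-1}\cdot X\ll D+m_IA\ll D.\qedhere
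\]
\end{proof}

Next, we use Theorem \ref{curves} to find a fibre of $X$ on which $x_j$ has large height.

\begin{lemma}\label{fibre}
Let $s_l\geq0$ be integers for $l\in I$, and let $X_0\subsetneq X$ be closed. There are $f_l$-preperiodic points $\beta_l\in\Qb$ such that the set
\[
Y=\{y\in X\mid f_l^{s_l}(y_l)=\beta_l\text{ for all }l\in I\}
\]
has exactly $A\prod_{l\in I}d^{s_l}$ points, does not meet $X_0$, and satisfies $\hh_j(y_j)\gg B/(m_iA)$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Let $W$ be a variety defined in multidegree $\bfm$ having $X$ as a component. Put $Q=n(n+2)m_iA$, and let $\mathcal Z_Q$ be the set given by Theorem \ref{curves} for $(f_i,f_j)$.
We add to $X_0$ the points of $X$ lying on another component of $W$, and those sent by $(x_i,x_j)$ into a curve of $\mathcal Z_Q$. Since $j$ is free, we still have $X_0\neq X$.

For $\xi$ in a dense open set $U'\subset(\PP)^{I'}$, the fibre $X_\xi$ of $X\to(\PP)^{I'}$ is a reduced curve with no component in $X_0$.
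The components of the geometric generic fibre are conjugate to each other. After shrinking $U'$, we may therefore assume that all the components of $X_\xi$ have the same intersection number with each $L_l$.
Let $t$ be their number and let $C$ be one of them. By \eqref{maximal},
\[
a=L_i\cdot C=A/t,\qquad b=L_j\cdot C=B/t,\qquad \deg_{\bfm}(C)\leq n\,m_iA/t .
\]
The curve $C$ is a component of $W\cap\{x_l=\xi_l,\ l\in I'\}$, so it is incompletely defined in multidegree $\bfm$. By Corollary \ref{lower}(b), its geometric genus $\gamma$ satisfies
\[
a+b+\gamma\leq(n+2)\deg_{\bfm}(C)\leq Q/t .
\]
Since $C\not\subset X_0$, Theorem \ref{curves} applies to the normalization of $C$ with the functions $x_i,x_j$.
Hence, with finitely many exceptions, the points $y\in X_\xi$ with $y_i$ preperiodic satisfy $\hh_j(y_j)\geq cB/Q$.

The map $(f_l^{s_l}\circ x_l)_{l\in I}:X\to(\PP)^I$ has degree $A\prod d^{s_l}$. Over a dense open set $U\subset\mathbb{A}^I$, its fibres have exactly this many points and avoid $X_0$.
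By the density of preperiodic points, we can choose a preperiodic point $(\beta_l)_{l\in I'}$ in the projection of $U$, all of whose preimages $\xi$ under $(f_l^{s_l})_{l\in I'}$ lie in $U'$.
The corresponding fibres $X_\xi$ contain finitely many exceptions in total. It remains to choose a preperiodic $\beta_i$ such that $(\beta_l)_{l\in I}\in U$ and $Y$ contains none of them.
\end{proof}

If the small points of $X$ determined its equations, then the heights in this fibre would be small. The next proof makes this precise.

\begin{proposition}\label{det}
There are a constant $\eta=\eta(\Phi)>0$, an integer $k_*\ll\ell(\bfm)$ and a form in $R_{k_*\bfm'}$ which does not vanish identically on $X$ and vanishes at every $z\in X(\Qb)$ with $\hh_{\bfm'}(z)\leq\eta$.
\end{proposition}

\begin{proof}
Let $k\geq1$ and $\eta>0$ be parameters, and put $\bfw=(n+1)k\bfm'$. Assume that no form in $R_{\bfw}$ has the required properties.
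Let $\mathcal R$ be the quotient of $R_{\bfw}$ by the forms vanishing on $X$, and let $N=\dim\mathcal R$.
By assumption, there are points $z_1,\ldots,z_N\in X(\Qb)$ with $\hh_{\bfm'}(z_\alpha)\leq\eta$ at which evaluation is an isomorphism $\mathcal R\to\Qb^N$. We fix homogeneous coordinates for them.

Choose $G_1,\ldots,G_{n-r}\in R_{\bfm}$ whose zero set has $X$ as a component. For $l\in I\cup\{j\}$, define $s_l$ by $d^{s_l}\leq km'_l<d^{s_l+1}$.
Let $X_0$ consist of the points of $X$ which lie on another component of this zero set or satisfy $f_j^{s_j}(x_j)=\infty$. Take $\beta_l$ and $Y$ from Lemma \ref{fibre}.
By Theorem \ref{chardin}, Lemma \ref{weights} and \eqref{maximal},
\begin{equation}\label{size}
N\ll k^rD\ll\card(Y).
\end{equation}
For $y\in Y$ put $t_y=f_j^{s_j}(y_j)\in\Qb$. Since $d^{s_j}\geq km_iA/(dB)$, there are positive constants $c_1,c_2$, depending only on $\Phi$, such that
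\begin{equation}\label{large}
h(t_y)\geq d^{s_j}\hh_j(y_j)-c_2\geq c_1k-c_2 .
\end{equation}

\emph{A polynomial vanishing at the $t_y$.}
Consider the forms
\[
u_l=F^{(s_l)}_{l,0}-\beta_lF^{(s_l)}_{l,1}\quad(l\in I),\qquad u(t)=F^{(s_j)}_{j,0}-tF^{(s_j)}_{j,1}.
\]
For $t\in\Qb$, let $\mathcal U(t)\subset\mathcal R$ be the image of the part of multidegree $\bfw$ of the ideal generated by $u(t)$ and the $u_l$. Let $\rho$ be the dimension of $\mathcal U(t)$ for general $t$.

The points of $Y$ are isolated common zeros of the $n$ forms $G_1,\ldots,G_{n-r}$ and $u_l$, which have multidegree $\leq k\bfm'$. Lemma \ref{bezoutian} gives elements $P_y\in\mathcal R$ with $P_y\in\mathcal U(t)$ for all $t\neq t_y$.

Fix $t_0$ and put $Y_0=\{y\in Y\mid t_y=t_0\}$. Let $\mathcal P$ be the span of the $P_y$ with $y\in Y_0$.
For general $t$, the space $\mathcal U(t)+\mathcal P$ equals $\mathcal U(t)$. A rank can only drop under specialization, so $\dim(\mathcal U(t_0)+\mathcal P)\leq\rho$.
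On the other hand, $\mathcal U(t_0)$ vanishes on $Y_0$, whereas $\mathcal P$ takes arbitrary values there. Hence
\begin{equation}\label{drop}
\dim\mathcal U(t_0)\leq\rho-\card(Y_0).
\end{equation}

The space $\mathcal U(t)$ is spanned by elements $\psi u_l$ and $\psi u(t)$, where $\psi$ runs over products as in Lemma \ref{span}. Choose $\rho$ of these elements which are linearly independent over $\Qb(t)$. Complete them, with such products $\psi\in R_{\bfw}$, to a basis $\phi_1,\ldots,\phi_N$ of $\mathcal R\otimes\Qb(t)$.
Then
\[
\Theta(t)=\det\big(\phi_{\alpha'}(z_\alpha)\big)_{1\leq\alpha,\alpha'\leq N}\in\Qb[t]
\]
is not zero. By \eqref{drop}, the matrix has corank at least $\card(Y_0)$ at $t_0$, so $\Theta$ vanishes there to at least this order. Thus $\prod_{y\in Y}(t-t_y)$ divides $\Theta$.

\medskip
\emph{The height of its roots.}
Let $v$ be a place of a number field containing all the data, including the roots of $\Theta$. Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise.
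By \eqref{green} and Lemma \ref{span}, for $|t|_v\leq1$ we have
\[
\log|\phi_{\alpha'}(z_\alpha)|_v\leq\sum_{l=1}^nw_l\,\mathcal G_{l,v}(z_{\alpha,l})+O(\theta_v\ell(\bfw))+\sum_{l\in I}\log^+|\beta_l|_v+\epsilon_v\log2 .
\]
The $v$-adic Mahler measure of $\Theta$ is at most the supremum of $|\Theta|_v$ on the closed unit disc. Expanding the determinant costs a further factor $(N!)^{\epsilon_v}$.
We sum over $v$ and apply the product formula to the leading coefficient of $\Theta$. The $\beta_l$ are preperiodic, so $h(\beta_l)=O(1)$, and $\log N\ll\ell(\bfw)$. We obtain
\[
\sum_{y\in Y}h(t_y)\leq\sum_{\alpha=1}^N\hh_{\bfw}(z_\alpha)+O(N\ell(\bfw))\ll N\big(k\eta+\log k+\ell(\bfm)\big),
\]
where the last step uses Lemma \ref{weights}. Together with \eqref{size} and \eqref{large}, this gives
\[
c_1k-c_2\leq c_3\big(k\eta+\log k+\ell(\bfm)\big)
\]
for a constant $c_3=c_3(\Phi)$. The inequality fails for $\eta=c_1/(2c_3)$ and $k=\lceil c_4\ell(\bfm)\rceil$, if $c_4=c_4(\Phi)$ is large enough. So the statement holds with $k_*=(n+1)k$.
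\end{proof}

The multidegree $\bfm'$ may be far from proportional to $\bfm$. A comparison of Hilbert functions brings us back to a multiple of $\bfm$.

\begin{theorem}\label{hypersurface}
There is a constant $c_5=c_5(\Phi)$ with the following property. Let $X$ be an irreducible variety, incompletely defined in multidegree $\bfm$, which is not preperiodic. For every integer $k\geq c_5\ell(\bfm)$, some form in $R_{k\bfm}$ vanishes at all the preperiodic points of $X$ but not on $X$.
\end{theorem}

\begin{proof}
It suffices to find one such $k\ll\ell(\bfm)$, since we can multiply by forms not vanishing on $X$.
If $X$ is weakly special, it has no preperiodic point and there is nothing to prove.
Otherwise, Lemma \ref{free} provides the data of this section. The form of Proposition \ref{det} cuts out on $X$ a variety $E$ of pure dimension $r-1$ containing the preperiodic points of $X$. By Lemma \ref{weights},
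\[
\deg_{\bfm}(E)\leq k_*\,L_{\bfm'}L_{\bfm}^{r-1}\cdot X\leq k_*\deg_{\bfm'}(X)\ll\ell(\bfm)D .
\]
Theorem \ref{chardin} and Corollary \ref{lower}(a) give, for $\nu\geq1$,
\[
H(E;(n+1)\nu\bfm)\ll\nu^{r-1}\ell(\bfm)D\qquad\text{and}\qquad H(X;(n+1)\nu\bfm)\geq\nu^rD .
\]
For a suitable $\nu\ll\ell(\bfm)$, the first Hilbert function is smaller than the second. Then some form of multidegree $(n+1)\nu\bfm$ vanishes on $E$ and not on $X$.
\end{proof}

\section{Induction}

Theorem \ref{hypersurface} cannot simply be iterated, since a component of a hypersurface section of $X$ may need equations of much larger degree.
We avoid this with the two-step induction of \cite[Theorems 2.2 and 1.2]{AV09}.

Fix $\bfm$, and define $k_0=1$ and $k_{s+1}=k_s\lceil c_5\ell(k_s\bfm)\rceil$. By induction,
\begin{equation}\label{ks}
k_s\ll\ell(\bfm)^s\qquad(0\leq s\leq n).
\end{equation}

\begin{proposition}\label{inner}
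Let $V$ be defined over $\Qb$ in multidegree $\bfm$, and let $W\subset(\PP)^n$ be irreducible of dimension $w$. Then one of the following holds:
\begin{itemize}
\item[(a)] $W\subset Z\subset V$ for some preperiodic variety $Z$;
\item[(b)] some form of multidegree $k_{n-w}\bfm$ vanishes at all the preperiodic points of $W\cap V$ but not on $W$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume that both fail. Multiplying by forms not vanishing on $W$, we see that, for every $k\leq k_{n-w}$, a form in $R_{k\bfm}$ vanishing at the preperiodic points of $W\cap V$ vanishes on $W$.
In particular $W\subset V$. As (a) fails, $V\neq(\PP)^n$.

Let $V_s$ be the zero set of all the forms in $R_{k_s\bfm}$ vanishing on $W$, so that
\[
V\supset V_0\supset V_1\supset\cdots\supset V_{n-w}\supset W .
\]
We claim that every component of $V_s$ containing $W$ has dimension at most $n-1-s$. This is clear for $s=0$.

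Let $s<n-w$, and let $X$ be a component of $V_s$ containing $W$. It is incompletely defined in multidegree $k_s\bfm$, and it is not preperiodic because (a) fails.
By Theorem \ref{hypersurface}, some form in $R_{k_{s+1}\bfm}$ vanishes at the preperiodic points of $X$ but not on $X$. This form vanishes on $W$, so $X\not\subset V_{s+1}$.
Hence every component of $V_{s+1}$ containing $W$ is strictly contained in such an $X$, which proves the claim.

For $s=n-w$, the claim contradicts $\dim W=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
We first reduce to varieties over $\Qb$. Write each equation of $V$ as a combination of forms in $R_{\bfm}$, with complex coefficients linearly independent over $\Qb$.
These forms define a subvariety of $V$ with the same algebraic points, hence with the same preperiodic subvarieties. We replace $V$ by it.

Let $\mathcal B$ be any finite set of $r$-dimensional maximal preperiodic subvarieties of $V$. For $w=n,\ldots,r$, we construct a variety $Y_w$ of pure dimension $w$ which contains the members of $\mathcal B$ and satisfies
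\[
\deg_{\bfm}(Y_w)\leq n!\,|\bfm|\,k_0\cdots k_{n-w-1}.
\]
We start with $Y_n=(\PP)^n$. Let $w>r$, and let $W$ be a component of $Y_w$ containing a member of $\mathcal B$.
By the maximality of that member, case (a) of Proposition \ref{inner} does not occur. So there is a form $F_W$ as in case (b).
Preperiodic points are dense in the members of $\mathcal B$, so $F_W$ vanishes on all those contained in $W$.
We take for $Y_{w-1}$ the union of the sets $W\cap\{F_W=0\}$. B\'ezout's theorem gives $\deg_{\bfm}(Y_{w-1})\leq k_{n-w}\deg_{\bfm}(Y_w)$, as required.

The members of $\mathcal B$ are components of $Y_r$. By \eqref{ks}, the sum of their degrees is
\[
\ll|\bfm|\,\ell(\bfm)^{0+1+\cdots+(n-r-1)} .
\]
This bound does not depend on $\mathcal B$, and the theorem follows.
\end{proof}

\section{Proof of the height bound}

For a hypersurface, the weights of Section \ref{interpolation} do not change. This is why Theorem \ref{height} has no logarithmic loss in the height.

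\begin{proof}[Proof of Theorem \ref{height}]
(a) No coordinate is constant on $X$, because $n\geq2$ and all the $m_l$ are positive. So $X$ is not weakly special.
If $J$ is the complement of $\{l\}$, then $e_J=m_l$ and $m_Je_J=|\bfm|$. Hence every set $I$ with $n-1$ elements is maximal, and the remaining index $j$ is free by Lemma \ref{free}.
In the notation of Section \ref{interpolation}, we have $A=m_j$ and $B=m_i$, so $\bfm'=\bfm$.
By Proposition \ref{det}, the points with $\hh_{\bfm}\leq\eta$ lie in a divisor $E\subset X$ with $\deg_{\bfm}(E)\leq k_*\,n!\,|\bfm|\ll|\bfm|\ell(\bfm)$.

(b) Choose $I$ with $e_I>0$ and, by Lemma \ref{free}, a free index $j$. The image of $X$ in $(\PP)^{I\cup\{j\}}$ is a hypersurface. Let $S$ be the set of variables occurring in its equation.
Then $j\in S$, since $e_I>0$. Moreover $\card(S)\geq2$, since $x_j$ is not constant.

The image $X'$ of $X$ in $(\PP)^S$ is a hypersurface whose multidegree $(m_l)_{l\in S}$ satisfies
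\[
1\leq m_l\leq e_{(I\cup\{j\})\setminus\{l\}}\leq\deg(X).
\]
The index $j$ is free for $X'$ with respect to $S\setminus\{j\}$. So the argument of (a) applies to $X'$ and $(f_l)_{l\in S}$, and the points of $X'$ with $\sum_{l\in S}m_l\hh_l\leq\eta$ are not Zariski dense. We may use the same $\eta$ for the finitely many sets $S$.
Every point $z\in X(\Qb)$ with $\hh(z)\leq\eta/\deg(X)$ maps to one of these points. Hence $\ess(X)\geq\eta/\deg(X)$.
\end{proof}

\section{Examples}

We finish by checking that the powers of the degree in Theorems \ref{count} and \ref{height} cannot be improved.

\begin{example}
Let $\bfm$ be arbitrary. For each $l$, take a polynomial $P_l\in\Qb[z]$ of degree $m_l$ whose roots are distinct and $f_l$-preperiodic. Take $\lambda_1,\ldots,\lambda_n\in\CC$ linearly independent over $\Qb$, and let $V$ be the hypersurface
\[
\lambda_1P_1(x_1)+\cdots+\lambda_nP_n(x_n)=0 .
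\]
Its algebraic points in $\mathbb{A}^n$ are the $|\bfm|$ common zeros of the $P_l(x_l)$. They are preperiodic, and none of them lies on a preperiodic subvariety of $V$ of positive dimension. Thus $\card(V_\prep^0)\geq|\bfm|$.
\end{example}

\begin{example}
Let $n=2$. Take preperiodic points $\alpha_1$ of $f_1$ and $\alpha_2$ of $f_2$ which are not critical values of any iterate. This excludes only finitely many preperiodic points.
Let $C$ be the graph of a M\"obius map over $\Qb$ which sends $\alpha_1$ to $\alpha_2$, and some other $f_1$-preperiodic point to a point which is not $f_2$-preperiodic. Then $C$ is not weakly special.

The curve $(f_1^s,f_2^t)^{-1}(C)$ is defined over $\Qb$ in bidegree $(d^s,d^t)$. It has no preperiodic component, and it contains at least $d^{s+t}$ preperiodic points.

Now let $C_s$ be a component of $\Phi^{-s}(C)$. Then $\ess(C_s)=d^{-s}\ess(C)$ and $\deg(C_s)\leq2d^s$, so
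\[
\ess(C_s)\leq\frac{2\ess(C)}{\deg(C_s)} .
\]
By Theorem \ref{height}(b), $\deg(C_s)$ tends to infinity. So that bound is optimal up to the constant.
\end{example}

\begin{remark}
Theorem \ref{height} fails as stated if two coordinates are exceptional. For $f_1=f_2=z^2$, the curves $x_2=2^{1/k}x_1$ have degree $2$ and are not weakly special, while their essential minimum $(\log2)/k$ tends to zero.
\end{remark}

\end{document}
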